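\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{a4}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\ddc}{{dd^c}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\U}{\mathbb{U}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Cc}{\mathscr{C}}
\newcommand{\Lc}{\mathscr{L}}
\newcommand{\id}{{\rm id}}

\title{Rate of equidistribution of saddle periodic points for H\'enon-type automorphisms of $\C^k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $f$ be a H\'enon-type automorphism of $\C^k$ with main dynamical degree $d$. We show that its periodic points of period $n$ converge to the equilibrium measure at the speed $d^{-n/k+o(n)}$ against test functions of class $\Cc^2$. The same bound holds for the proportion of these points which are not saddles of the expected index. In each dimension, an example shows that $1/k$ cannot be replaced by a number larger than $1/(k-1)$. The main tool is an estimate for Monge-Amp\`ere masses on the set of points that carry a slowly growing tangent vector.
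\end{abstract}

\noindent
{\bf Classification AMS 2020:} 37F80, 32U15, 32H50.

\section{Introduction} \label{intro}

Consider a non-affine polynomial automorphism $f$ of $\C^k$, $k\geq 2$. As birational maps of $\P^k$, both $f$ and $f^{-1}$ have points of indeterminacy at infinity, which form two analytic sets $I_+$ and $I_-$. This paper concerns the following class, due to Sibony \cite{Sibony}.

\begin{definition} \rm
The automorphism $f$ is {\it of H\'enon type}, or {\it regular}, when $I_+$ and $I_-$ are disjoint.
\end{definition}

Fix such a map. We will use the following facts from \cite{Sibony}, see also the introduction of \cite{DS}. Let $d_\pm\geq 2$ be the algebraic degree of $f^{\pm1}$. Then
$$d:=d_+^p=d_-^{k-p}$$
for an integer $1\leq p\leq k-1$, determined by $\dim I_-=p-1$. The {\it Green functions}
$$G^\pm:=\lim_{n\to\infty} d_\pm^{-n}\log^+\|f^{\pm n}\|$$
are continuous and plurisubharmonic (psh) on $\C^k$ and satisfy $G^\pm\circ f^{\pm1}=d_\pm G^\pm$. The difference $G^\pm-\log^+\|x\|$ is bounded from above, and it is bounded outside any neighbourhood of $I_\pm$ in $\P^k$. The function $G^+$ vanishes on the support of $T_+:=(\ddc G^+)^p$, and $G^-$ vanishes on that of $T_-:=(\ddc G^-)^{k-p}$. The {\it equilibrium measure} $\mu:=T_+\wedge T_-$ is an invariant probability measure with compact support.

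Write $P_n$ for the set of fixed points of $f^n$ in $\C^k$ and $SP_n$ for the subset of saddle points. Both sets are equidistributed with respect to $\mu$ when $n\to\infty$. This was proved by Bedford-Lyubich-Smillie \cite{BLS} for $k=2$ and by Dinh-Sibony \cite{DS} for every $k$. Luo-Zhou extended the result to H\'enon-like maps, to automorphisms of compact K\"ahler manifolds with simple action on cohomology and to classes of meromorphic maps \cite{LZ1,LZ2,LZ3}. None of these theorems gives a speed.

For endomorphisms of $\P^k$, de Th\'elin-Dinh-Kaufmann showed that the speed is exponential \cite{DDK1}, see also Yap \cite{Yap} for surfaces over number fields. For rational maps of degree $d$ on $\P^1$, Gauthier-Vigny obtained the rate $(nd^{-n})^{1/2}$ against Lipschitz functions \cite{GV}. The work closest to ours is the recent paper \cite{DDK2} of de Th\'elin-Dinh-Kaufmann, which proves exponential convergence for H\'enon maps of $\C^2$. Their method is a quantitative Pesin theory built on laminar currents, and its error terms involve the H\"older exponents of $G^\pm$ and a small auxiliary parameter. To our knowledge, no speed was known for $k\geq 3$.

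Our main result holds in every dimension, with an exponent that depends only on $d$ and $k$.

\begin{theorem} \label{th_main}
There is a constant $c>0$, depending only on $f$, with the following property. Let $Q_n$ be $P_n$, counted with or without multiplicity, or $SP_n$. Then for all $n\geq 2$, $0<\alpha\leq 2$ and every function $\varphi$ of class $\Cc^\alpha$ on $\C^k$,
$$\Big| d^{-n}\sum_{x\in Q_n}\varphi(x)-\langle\mu,\varphi\rangle\Big|\leq e^{c\sqrt{n\log n}}\, d^{-\frac{\alpha n}{2k}}\,\|\varphi\|_{\Cc^\alpha}.$$
\end{theorem}

Up to the subexponential factor, this is the error made by a cubic grid of $d^n$ points in real dimension $2k$. We also control the multipliers. For $0\leq t<1$, let $S_n(t)$ be the set of $x\in P_n$ such that $Df^n(x)$ has $p$ eigenvalues of modulus larger than $d_+^{tn/2}$ and $k-p$ eigenvalues of modulus smaller than $d_-^{-tn/2}$. These are simple fixed points of $f^n$, and $P_n$ has exactly $d^n$ points counted with multiplicity, see Lemma \ref{lemma_g}.

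\begin{theorem} \label{th_count}
There is a constant $c>0$, depending only on $f$, such that for all $n\geq 2$ and $0\leq t<1$,
$$0\leq 1-d^{-n}\,\# S_n(t)\leq e^{c\sqrt{n\log n}}\, d^{-\frac{(1-t)n}{k}}.$$
\end{theorem}

The theorem of \cite{DS} also treats the set $SP_n^\epsilon$, $0<\epsilon<1$, defined like $S_n(t)$ with the thresholds $(d_+-\epsilon)^{n/2}$ and $(d_--\epsilon)^{-n/2}$. This set contains $S_n(t)$ as soon as $d_\pm^t\geq d_\pm-\epsilon$. Hence Theorem \ref{th_main} holds for $Q_n=SP_n^\epsilon$, with $d^{-\alpha n/2k}+d^{-(1-t)n/k}$ in place of $d^{-\alpha n/2k}$. So all three convergences in \cite{DS} are exponentially fast.

The next statement shows that there is little room left in the exponent.

\begin{proposition} \label{prop_example}
For every $k\geq 2$, there are a H\'enon-type automorphism of $\C^k$ and a smooth function $\varphi$ with compact support such that, for all $n\geq 1$,
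$$d^{-n}\sum_{x\in P_n}\varphi(x)-\langle\mu,\varphi\rangle=d^{-\frac{n}{k-1}} \qquad\text{and}\qquad 1-d^{-n}\,\#S_n(0)\geq d^{-\frac{n}{k-1}}.$$
\end{proposition}

Thus, in Theorem \ref{th_main} for $\alpha=2$ and in Theorem \ref{th_count} for $t=0$, the best exponent valid for all H\'enon-type maps of $\C^k$ lies between $1/k$ and $1/(k-1)$. We do not determine its exact value.

Let us outline the proof. Put $\Lambda:=d^{n/k}$ and split $n=n_++n_-$ in such a way that $f^{n_+}$ and $f^{-n_-}$ both have degree comparable to $\Lambda$. Then $P_n$ is the zero set of the map $g:=f^{n_+}-f^{-n_-}$, which is proper of topological degree $\Lambda^k$. This is a variant of the projection $(x,y)\mapsto x-y$ of the graph of $f^n$ used in \cite{DS}. Average the fibers $g^{-1}(z)$ over an exponentially small sphere centered at $0$. We get a Monge-Amp\`ere measure $\nu$, and one integration by parts shows that $\nu-d^n\mu$ is of size $n\Lambda^{k-1}$.

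The difficulty is to pass from $g^{-1}(z)$ to $g^{-1}(0)$. The model $x\mapsto x^{d^n}$ discussed in \cite{DS} shows what can go wrong: its fibers over an exponentially small circle are close to the unit circle, while its fiber over $0$ is the origin. In our situation, Newton's method moves a point of $g^{-1}(z)$ to a nearby periodic point unless the corresponding differential of $f^n$ has an eigenvalue close to $1$. In that case, at some moment of the orbit, there is a tangent vector that grows neither in the future nor in the past.

The core of the paper is Proposition \ref{prop_slow}. It says that such a vector costs one factor $\Lambda$ out of $\Lambda^k$. We prove it by lengthening the time interval in about $\sqrt{n/\log n}$ steps, keeping track of the Gauss map of the graph of the iterates. The same proposition bounds the number of points with a wrong index. We need no Pesin theory, no laminarity and no densities of currents.

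Several ideas come from earlier work. That a non-expanded direction lowers the growth of volume is the principle behind de Th\'elin's inequalities for Lyapunov exponents \cite{deThelin}. Our induction is modelled on Yomdin's theory \cite{Yomdin} and on the treatment of neutral pieces of orbits by Buzzi-Crovisier-Sarig \cite{BCS}, with integrations by parts in place of reparametrizations. Deducing hyperbolicity from the absence of bounded tangent orbits goes back to Ma\~n\'e \cite{Mane}. Cutting an orbit into a forward and a backward part is a device of Dinh \cite{Dinh}.

\section{Preliminaries on Green functions and Monge-Amp\`ere masses} \label{section_prelim}

We put $\ddc:=\frac{i}{\pi}\partial\overline\partial$ and $\beta:=\ddc\|x\|^2$. Positivity of forms is understood in the strong sense. The letter $C$ denotes a positive constant which depends only on $f$ and may change from line to line. We always assume $n\geq 2$, so that constants can be absorbed in $n^C$ or $e^{Cn}$.

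We use Bedford-Taylor theory for continuous psh functions as presented in \cite{Klimek}. In particular, if $u,v$ are continuous psh functions on $\C^k$, the comparison principle gives
\begin{equation} \label{eq_comparison}
\int_{\C^k}(\ddc u)^k\leq \int_{\C^k}(\ddc v)^k \quad \text{when } u\leq v+O(1) \text{ and } \lim_{x\to\infty}v(x)=+\infty.
\end{equation}

\medskip\noindent
{\bf Green function of a time interval.}
We call {\it window} a set of consecutive integers $V=\{-a,\ldots,b\}$ with $a,b\geq 0$. Define
$$G_V:=\max(d_+^bG^+,d_-^aG^-) \qquad\text{and}\qquad w_V:=\sum_{j\in V}\log(1+\|f^j\|^2).$$
As $I_+$ and $I_-$ are disjoint, the function $\max(G^+,G^-)-\log^+\|x\|$ is bounded. Composing it with $f^j$ and taking the maximum over $j\in V$, we get, uniformly in $V$,
\begin{equation} \label{eq_growth}
\Big|\max_{j\in V}\log^+\|f^j\|-G_V\Big|\leq C \qquad\text{and}\qquad 0\leq w_V\leq 2\,\#V\,(G_V+C).
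\end{equation}

\begin{lemma} \label{lemma_GV}
We have $(\ddc G_V)^k=d^{a+b}\mu$. The mass of $(\ddc w_V)^k$ on $\C^k$ is at most $(2\,\#V)^kd^{a+b}$.
\end{lemma}
\proof
For locally bounded psh functions $u,v$, B\l ocki \cite{Blocki} proved that $w:=\max(u,v)$ satisfies
$$(\ddc w)^k=\ddc w\wedge\sum_{i=0}^{k-1}(\ddc u)^i\wedge(\ddc v)^{k-1-i}-\sum_{i=1}^{k-1}(\ddc u)^i\wedge(\ddc v)^{k-i}.$$
Take $u=d_+^bG^+$ and $v=d_-^aG^-$. On the support of $(\ddc u)^p=d^bT_+$ we have $u=0$ and $w=v$. Hence $(\ddc u)^{p+1}=0$ and $\ddc w\wedge(\ddc u)^p=\ddc v\wedge(\ddc u)^p$. The symmetric identities hold for $(\ddc v)^{k-p}=d^aT_-$. So only the terms $i=p-1,p$ of the first sum and the term $i=p$ of the second one remain, and each of them equals $d^{a+b}\mu$. This gives the first assertion. The second one follows from \eqref{eq_comparison} and \eqref{eq_growth}.
\endproof

\noindent
{\bf The equation of periodic points.}
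From now on, we use the notation
$$n_+:=\lfloor pn/k\rfloor,\qquad n_-:=n-n_+,\qquad W:=\{-n_-,\ldots,n_+\},\qquad \Lambda:=d^{n/k}$$
and
$$g:=f^{n_+}-f^{-n_-}.$$
Since $d_+=d^{1/p}$ and $d_-=d^{1/(k-p)}$, we have
\begin{equation} \label{eq_balanced}
d_+^{n_+}\leq \Lambda \qquad\text{and}\qquad d_-^{n_-}\leq C\Lambda.
\end{equation}
The zero set of $g$ is $P_n$, and $f^n-\id=g\circ f^{n_-}$.

For $r>0$, the measure $(\ddc\log\max(\|z\|,r))^k$ is the uniform probability measure $\sigma_r$ on the sphere $\|z\|=r$. So if $g$ is proper, then
\begin{equation} \label{eq_fibers}
\big(\ddc\log\max(\|g\|,r)\big)^k=\int\Big(\sum_{g(x)=z}\delta_x\Big)d\sigma_r(z),
\end{equation}
where fibers are counted with multiplicity. The next lemma is a precise form of the fact, used in \cite{DS}, that near the diagonal the graphs of the $f^n$ stay in a fixed box.

\begin{lemma} \label{lemma_g}
We have $\big|\log^+\|g\|-G_W\big|\leq C$ on $\C^k$. The map $g$ is proper of topological degree $d^n$. In particular, $f^n$ has $d^n$ fixed points counted with multiplicity.
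\end{lemma}
\proof
The bound $\log^+\|g\|\leq G_W+C$ follows from \eqref{eq_growth}. Suppose that the opposite bound fails along a sequence of pairs $(n,x)$. Put $y:=f^{-n_-}(x)$, $y':=f^{n_+}(x)$ and
$$s:=G_W(x)=\max(G^-(y),G^+(y')).$$
We have $G^+(y)=d_+^{-n}G^+(y')\leq s/2$ and $G^-(y')=d_-^{-n}G^-(y)\leq s/2$. It follows that $\log^+\max(\|y\|,\|y'\|)=s+O(1)$.

By assumption, $\log^+\|y-y'\|-s\to-\infty$. So $s\to\infty$, and both $\log\|y\|$ and $\log\|y'\|$ are equal to $s+O(1)$. Moreover, after extraction, $y$ and $y'$ converge in $\P^k$ to the same point at infinity. This point is in $I_+$ because $G^+(y)-\log\|y\|\to-\infty$. It is in $I_-$ because $G^-(y')-\log\|y'\|\to-\infty$. This is a contradiction.

Hence $g$ is proper. By \eqref{eq_fibers}, its degree is the mass of $(\ddc\log^+\|g\|)^k$. This mass is $d^n$ by \eqref{eq_comparison} and Lemma \ref{lemma_GV}.
\endproof

The proof also works for $n=1$. The following lemma says that an orbit which almost closes up stays almost periodic for several periods.

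\begin{lemma} \label{lemma_almost}
There are constants $R,c_1\geq 1$, depending only on $f$, with the following property. Suppose that $\theta:=\|f^{i+n}(x)-f^i(x)\|\leq e^{-c_1n}$ for some $|i|\leq 2n$. Then for every $|j|\leq 3n$,
$$\|f^j(x)\|\leq R \qquad\text{and}\qquad \|f^{j+n}(x)-f^j(x)\|\leq e^{c_1n}\theta.$$
\end{lemma}
\proof
Apply Lemma \ref{lemma_g} and \eqref{eq_growth} at the point $f^{i+n_-}(x)$. We get a constant $R_0$ such that $\|f^j(x)\|\leq R_0$ for $i\leq j\leq i+n$. Put $R:=R_0+1$ and let $M\geq 2$ be a Lipschitz constant for $f^{\pm1}$ on the closed ball of radius $R$. Choose $c_1$ with $e^{c_1n}\geq 2M^{5n}$.

By induction on $|j-i|\leq 5n$, the number $\theta_j:=\|f^{j+n}(x)-f^j(x)\|$ is at most $M^{|j-i|}\theta$, and $f^j(x)$, $f^{j+n}(x)$ lie in that ball. Indeed, the distance from each new point to some $f^l(x)$ with $i\leq l\leq i+n$ is bounded by a sum of distinct $\theta_j$'s already estimated, hence by $2M^{5n}\theta\leq 1$.
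\endproof

We fix $R$ and $c_1$, with $R$ so large that the ball of radius $R$ contains the support of $\mu$.

\medskip\noindent
{\bf An inequality of Chern-Levine-Nirenberg type.}
Our domains of integration will depend on $n$, so we need a version of this classical inequality with explicit constants.

\begin{lemma} \label{lemma_CLN}
Let $\rho\leq 0$ be a smooth function on $\C^k$ such that the sets $X(s):=\{\rho\geq -s\}$ are compact. Let $\Theta$ be a smooth positive closed $(1,1)$-form with $\ddc\rho\geq-\Theta$. Let $0\leq s<s+\epsilon\leq 2k+1$. Let $u$ be a continuous function on $\C^k$ with $\Theta+\ddc u\geq 0$, whose oscillation on $X(s+\epsilon)$ is at most $M$, where $M\geq 1$. Then for every smooth positive closed form $T$ of bi-degree $(k-i,k-i)$,
$$\int_{X(s)}(\Theta+\ddc u)^i\wedge T\leq \Big(\frac{c_kM}{\epsilon}\Big)^i\int_{X(s+\epsilon)}\Theta^i\wedge T,$$
where $c_k$ depends only on $k$.
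\end{lemma}
\proof
We replace the factors $\Theta+\ddc u$ by $\Theta$ one at a time, raising the level by $\epsilon':=\epsilon/k$ each time. So let $S$ be a positive closed current of bi-dimension $(1,1)$ and let $s\leq s'\leq s+\epsilon-\epsilon'$.

Choose a smooth convex function $\vartheta$ that vanishes on $(-\infty,-s'-\epsilon']$, with $0\leq\vartheta'\leq 1$ and $\vartheta(-s')\geq\epsilon'/2$. The function $\chi:=\vartheta\circ\rho$ is supported by $X(s'+\epsilon')$. It satisfies $0\leq\chi\leq 2k+1$ and $\ddc\chi\geq-\Theta$. After adding a constant to $u$, we have $-M\leq u\leq 0$ on $X(s+\epsilon)$. Therefore,
$$\frac{\epsilon'}{2}\int_{X(s')}(\Theta+\ddc u)\wedge S\leq\int\chi\,\Theta\wedge S+\int u\,\ddc\chi\wedge S\leq(2k+1+M)\int_{X(s'+\epsilon')}\Theta\wedge S.$$
Apply this successively to $S=(\Theta+\ddc u)^{i-l}\wedge\Theta^{l-1}\wedge T$ for $l=1,\ldots,i$.
\endproof

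\section{Points with slow tangent directions} \label{section_slow}

This section contains the main estimate. Fix a smooth function $\kappa\geq 0$ on $\C^k$ which vanishes for $\|x\|\leq R$, tends to $+\infty$ at infinity and satisfies $\ddc\kappa\leq\beta$. A suitable function of $\|x\|^2$, affine with small slope near infinity, will do. Fix $R'$ such that $\kappa>2k+1$ for $\|x\|\geq R'$, and put
$$\U:=\big\{x\in\C^k:\ \|f^j(x)\|<R' \text{ for all } j\in W\big\}.$$

\begin{definition} \rm
Let $V\subset W$ be a window, $0\leq q\leq k-1$ an integer and $A\geq 1$. We denote by $B(V,q,A)$ the compact set of points $x$ with the following two properties.
\begin{enumerate}
\item $\|f^j(x)\|\leq R$ for all $j\in W$.
\item There is a linear subspace $E\subset\C^k$ of codimension at most $q$ such that
$$\max_{j\in W}\|Df^j(x)v\|\leq A\max_{j\in V}\|Df^j(x)v\| \quad\text{for all } v\in E.$$
\end{enumerate}
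\end{definition}

We will use three pairs $(V,q)$, namely
\begin{equation} \label{eq_pairs}
(\{0\},\,k-1),\qquad (V_-,\,p-1),\qquad (V_+,\,k-p-1),
\end{equation}
where $V_-:=\{-n_-,\ldots,0\}$ and $V_+:=\{0,\ldots,n_+\}$. The first pair detects a vector which grows slowly in both time directions. The other two detect an excess of stable or of unstable directions. By \eqref{eq_balanced}, in all three cases
\begin{equation} \label{eq_V}
d^{\#V-1}\leq C\Lambda^{k-1-q}.
\end{equation}

\begin{proposition} \label{prop_slow}
Let $(V,q)$ be one of the pairs \eqref{eq_pairs} and let $A,M\geq 1$. If $u$ is a continuous psh function on $\C^k$ whose oscillation on $\U$ is at most $M$, then
$$\int_{B(V,q,A)}(\ddc u)^k\leq e^{C\sqrt{n\log n}}\,M^kA^{2(k-q)}\Lambda^{k-1}.$$
\end{proposition}

For comparison, $G_W$ is bounded on $\U$ uniformly in $n$, and its Monge-Amp\`ere mass there is $\Lambda^k$. The rest of the section is devoted to the proof.

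\medskip\noindent
{\bf Intermediate windows and Gauss maps.}
Put
$$N:=\big\lceil\sqrt{n/\log n}\,\big\rceil,\qquad \tau:=\frac nN+1,\qquad \epsilon:=\frac1{2N+2},\qquad \gamma:=(n+1)A^2.$$
For $0\leq m\leq N$, consider the window
$$W_m:=V\cup\big\{-\lfloor mn_-/N\rfloor,\ldots,\lfloor mn_+/N\rfloor\big\}.$$
So $W_0=V$ and $W_N=W$. From $W_m$ to $W_{m+1}$, the right end moves by at most $n_+/N+1$ and the left end by at most $n_-/N+1$. Both numbers are at most $\tau$, and \eqref{eq_balanced} gives
\begin{equation} \label{eq_step}
G_{W_{m+1}}\leq C\Lambda^{1/N}G_{W_m}.
\end{equation}

Define the K\"ahler forms
$$\Omega_m:=\sum_{j\in W_m}(f^j)^*\beta,\qquad \widetilde\Omega_m:=\gamma\Omega_0+\Omega_m$$
and the functions
$$\phi_m:=\log\frac{\widetilde\Omega_m^k}{\beta^k},\qquad \phi_m':=\log\frac{(\gamma\Omega_0)^{k-q}\wedge\widetilde\Omega_m^q}{\beta^k},\qquad \psi_m:=\sum_{j\in W_m}\kappa\circ f^j.$$
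Expanding the wedge-products, we see that $e^{\phi_m}$ and $e^{\phi_m'}$ are finite sums of squared moduli of holomorphic Jacobians. They are positive everywhere. Hence $\phi_m$ and $\phi_m'$ are smooth and psh. Geometrically, $\ddc\phi_m$ is the pull-back of a Fubini-Study form by the Gauss map of the graph of $(f^j)_{j\in W_m}$. Finally, put
$$h_m:=e^{\phi_m'-\phi_m},\qquad \rho_m:=\log h_m-\psi_m,\qquad \Theta_m:=\Omega_m+\ddc\phi_m$$
and $X_m(s):=\{\rho_m\geq-s\}$. We have $\ddc\rho_m\geq-\Theta_m$.

\begin{lemma} \label{lemma_pointwise}
We have $h_{m+1}\leq h_m\leq 1$ and $B(V,q,A)\subset X_N(2k)$. At every point of $X_m(2k+1)$, we have $\|f^j\|<R'$ for $j\in W_m$ and
\begin{equation} \label{eq_pointwise}
\Omega_m^{q+1}\leq C\gamma\,\Omega_0\wedge\Omega_m^q.
\end{equation}
\end{lemma}
\proof
At a given point, let $1>\lambda_1\geq\cdots\geq\lambda_k>0$ be the eigenvalues of $\gamma\Omega_0$ with respect to $\widetilde\Omega_m$. Then $h_m$ is the average of the $\binom kq$ products of $k-q$ of these numbers. Consequently,
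$$2^{-k}\lambda_{k-q}^{k}\leq h_m\leq\lambda_{k-q}<1.$$
By the min-max principle, each $\lambda_l$ is non-increasing in $m$. So is $h_m$.

At a point of $B(V,q,A)$, we have $\psi_N=0$, and $\Omega_N\leq\gamma\Omega_0$ on a subspace of dimension $k-q$. So for $m=N$ we get $\lambda_{k-q}\geq 1/2$ and $h_N\geq 4^{-k}\geq e^{-2k}$. This proves the inclusion.

At a point of $X_m(2k+1)$, we have $\psi_m\leq 2k+1$, which gives the bound on $\|f^j\|$. We also have $\lambda_{k-q}\geq e^{-2k-1}$. Diagonalize the two forms simultaneously:
$$\Omega_m=\sum_l e_l,\qquad \gamma\Omega_0=\sum_l\frac{\lambda_l}{1-\lambda_l}\,e_l,$$
with $e_l$ positive of rank one. A product of $q+1$ distinct forms $e_l$ contains one with $l\leq k-q$. Its coefficient in $\gamma\Omega_0\wedge\Omega_m^q$ is therefore at least $q!\,e^{-2k-1}$, while its coefficient in $\Omega_m^{q+1}$ is $(q+1)!$. This gives \eqref{eq_pointwise}.
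\endproof

In particular, Lemma \ref{lemma_CLN} applies to $(\rho_m,\Theta_m)$.

\medskip\noindent
{\bf The induction.}
For $0\leq r\leq k-q$, consider the masses
$$I_m(r,s):=\int_{X_m(s)}\Omega_0^r\wedge\Theta_m^{k-r}.$$
By convention, $I_m(k-q+1,s):=0$.

\begin{lemma} \label{lemma_step}
There is a constant $c_0>0$, depending only on $f$, such that the number $\Xi:=e^{c_0\tau}\gamma$ satisfies
$$I_{m+1}(r,s)\leq n^C\Big[\Lambda^{q/N}I_m(r,s+2\epsilon)+\Xi\,I_m(r+1,s+2\epsilon)\Big]$$
for $0\leq m<N$, $0\leq r\leq k-q$ and $0\leq s\leq 2k+1-2\epsilon$.
\end{lemma}
\proof
We first remove the new Gauss map. Put
$$\rho^*:=\log h_m-\psi_{m+1},\qquad \Theta^*:=\Omega_{m+1}+\ddc\phi_m,\qquad X^*(s):=\{\rho^*\geq-s\}.$$
Then $\ddc\rho^*\geq-\Theta^*$ and $X_{m+1}(s)\subset X^*(s)\subset X_m(s)$. On $X^*(2k+1)$, we have $\|f^j\|<R'$ for all $j\in W_{m+1}$. Each such $j$ is within distance $\tau$ of $W_m$. So the chain rule gives
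\begin{equation} \label{eq_chain}
\Omega_m\leq\Omega_{m+1}\leq e^{C\tau}\Omega_m \quad\text{on } X^*(2k+1).
\end{equation}
Hence $0\leq\phi_{m+1}-\phi_m\leq C\tau$ on this set. Since $\Theta_{m+1}=\Theta^*+\ddc(\phi_{m+1}-\phi_m)$, Lemma \ref{lemma_CLN} applied to $(\rho^*,\Theta^*)$ yields
$$I_{m+1}(r,s)\leq n^C\int_{X^*(s+\epsilon)}\Omega_0^r\wedge(\Theta^*)^{k-r}\leq n^C\sum_{i=0}^{k-r}F_i,$$
where
$$F_i:=\int_{X^*(s+\epsilon)}\Omega_0^r\wedge\Omega_{m+1}^i\wedge(\ddc\phi_m)^{k-r-i}.$$

Suppose that $i\leq q$. Put $w:=\Lambda^{-1/N}w_{W_{m+1}}$. On the ball of radius $R'$, we have $\beta\leq C\ddc\log(1+\|x\|^2)$. Therefore, $\Omega_{m+1}\leq C\Lambda^{1/N}\ddc w$ on $X^*(s+\epsilon)$, and
$$F_i\leq C\Lambda^{q/N}\int_{X_m(s+\epsilon)}(\Theta_m+\ddc w)^i\wedge\Omega_0^r\wedge\Theta_m^{k-r-i}.$$
On $X_m(2k+1)$, the function $G_{W_m}$ is bounded by $C$. So $0\leq w\leq Cn$ there, by \eqref{eq_growth} and \eqref{eq_step}. Lemma \ref{lemma_CLN} applied to $(\rho_m,\Theta_m)$ gives
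$$F_i\leq n^C\Lambda^{q/N}I_m(r,s+2\epsilon).$$

Suppose now that $i>q$. This can only happen for $r<k-q$. By \eqref{eq_chain} and \eqref{eq_pointwise}, we have on $X^*(s+\epsilon)$
$$\Omega_{m+1}^i\leq e^{C\tau}\Omega_m^i\leq e^{C\tau}\gamma\,\Omega_0\wedge\Omega_m^{i-1}.$$
Both $\Omega_m$ and $\ddc\phi_m$ are bounded by $\Theta_m$. Hence $F_i\leq e^{C\tau}\gamma\,I_m(r+1,s+\epsilon)$. The lemma follows.
\endproof

The expensive factor $\Xi$ appears only when $r$ increases. So it will be paid at most $k-q$ times in the whole induction, and not once at each step.

\begin{lemma} \label{lemma_initial}
For $0\leq r\leq k-q$, we have $I_0(r,2k+1-\epsilon)\leq n^C\Lambda^{k-1-q}$.
\end{lemma}
\proof
We have $\Omega_0\leq\Theta_0$ and $X_0(s)\subset\{\psi_0\leq s\}$. The function $\phi_0$ differs from $\log(\Omega_0^k/\beta^k)$ by a constant. On $\{\psi_0\leq 2k+1\}$, we have $\beta\leq\Omega_0\leq e^{Cn}\beta$, so the oscillation of $\phi_0$ on this set is at most $Cn$. Lemma \ref{lemma_CLN} with $\rho=-\psi_0$, $\Theta=\Omega_0$ and $u=\phi_0$ gives
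$$I_0(r,2k+1-\epsilon)\leq n^C\int_{\{\psi_0\leq 2k+1\}}\Omega_0^k\leq n^C\int_{\C^k}(\ddc w_V)^k.$$
We conclude with Lemma \ref{lemma_GV} and \eqref{eq_V}.
\endproof

\noindent
{\bf End of the proof of Proposition \ref{prop_slow}.}
Put $s_m:=2k+(2N-2m+1)\epsilon$. So $s_N=2k+\epsilon$, $s_m=s_{m+1}+2\epsilon$ and $s_0=2k+1-\epsilon$. Define
$$J_m:=\sum_{r=0}^{k-q}\Xi^r I_m(r,s_m).$$
Lemma \ref{lemma_step} gives $J_{m+1}\leq n^C\Lambda^{q/N}J_m$, and Lemma \ref{lemma_initial} gives $J_0\leq n^C\Xi^{k-q}\Lambda^{k-1-q}$. Thus,
$$J_N\leq n^{C(N+1)}\,\Xi^{k-q}\Lambda^{k-1}\leq e^{C\sqrt{n\log n}}A^{2(k-q)}\Lambda^{k-1},$$
because $N\log n$ and $\tau$ are both at most $C\sqrt{n\log n}$.

By Lemma \ref{lemma_pointwise}, we have $B(V,q,A)\subset X_N(2k)$ and $X_N(s_N)\subset\U$. A last application of Lemma \ref{lemma_CLN} gives
$$\int_{B(V,q,A)}(\ddc u)^k\leq\int_{X_N(2k)}(\Theta_N+\ddc u)^k\leq n^CM^kI_N(0,s_N)\leq n^CM^kJ_N.$$
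This proves the proposition.
\hfill $\square$

\section{Approximate periodic points} \label{section_approx}

Let $c_2\geq 6c_1$ be a large constant, depending only on $f$. It will be fixed by the proofs of Lemma \ref{lemma_multipliers} and Proposition \ref{prop_closing}. In those two proofs, the constants $C$ do not depend on $c_2$; elsewhere they may. Put
$$L:=c_2n,\qquad u_n:=\log\max(\|g\|,e^{-L}),\qquad \nu:=(\ddc u_n)^k.$$
By \eqref{eq_fibers}, the measure $\nu$ is an average of fibers of $g$. It is supported by $Y:=\{\|g\|=e^{-L}\}$, and Lemma \ref{lemma_almost} applies to all points of $Y$.

\begin{proposition} \label{prop_nu}
For every function $\varphi$ of class $\Cc^2$, we have
$$|\langle\nu-d^n\mu,\varphi\rangle|\leq Cn\Lambda^{k-1}\|\varphi\|_{\Cc^2}.$$
\end{proposition}
\proof
Both measures are supported by the closed ball of radius $R$. So we may assume that $\varphi$ is supported by the ball of radius $R+1$. By Lemma \ref{lemma_GV},
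$$\langle\nu-d^n\mu,\varphi\rangle=\sum_{i=0}^{k-1}\int(u_n-G_W)\,\ddc\varphi\wedge(\ddc u_n)^i\wedge(\ddc G_W)^{k-1-i}.$$
Lemma \ref{lemma_g} gives $|u_n-G_W|\leq Cn$. On the ball of radius $R+2$, the functions $|u_n|$ and $G_W$ are bounded by $C\Lambda$, see \eqref{eq_balanced}. By the usual Chern-Levine-Nirenberg inequality, the currents $(\ddc u_n)^i\wedge(\ddc G_W)^{k-1-i}$ have mass at most $C\Lambda^{k-1}$ on the ball of radius $R+1$. The result follows.
\endproof

\noindent
{\bf The exceptional set.}
Fix $0\leq t<1$. No constant below depends on $t$. Put
$$A:=4\max(d_+^{n_+},d_-^{n_-})^{t/2}.$$
Let $Z$ be the intersection of $Y$ with
$$B(V_-,p-1,1)\ \cup\ B(V_+,k-p-1,1)\ \cup\ \bigcup_{i=0}^{n-1}f^{-i}\big(B(\{0\},k-1,A)\big).$$

\begin{lemma} \label{lemma_Z}
We have $\nu(Z)\leq e^{C\sqrt{n\log n}}\Lambda^{k-1+t}$.
\end{lemma}
\proof
We claim that for each $0\leq i<n$, there is a continuous psh function $u$ on $\C^k$ with oscillation at most $Cn$ on $\U$ such that $(f^i)_*\nu\leq(\ddc u)^k$. Given the claim, we apply Proposition \ref{prop_slow} to each of the $n+2$ sets above. Since $A^2\leq C\Lambda^t$, this gives the lemma.

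Put $g':=g\circ f^{-i}$ and $u':=\log\max(\|g'\|,e^{-L})$, so that $(f^i)_*\nu=(\ddc u')^k$. The function $u'$ may be very large on $\U$, and we modify it away from $f^i(Y)$. By Lemma \ref{lemma_almost}, wherever one of the numbers $\|g\|$, $\|g'\|$ is at most $e^{-c_1n}$, the other one is at most $e^{c_1n}$ times larger. Define
$$\ell:=2\log\|g\|+L-2c_1n-1 \qquad\text{and}\qquad O:=\big\{\log\|g\|<-L+3c_1n+2\big\}.$$
Since $c_2\geq 6c_1$, we have $\|g\|\leq e^{-c_1n}$ on $\overline O$. Hence $u'\leq-L+4c_1n+2$ on $\overline O$, whereas $\ell=-L+4c_1n+3$ on the boundary of $O$. So the function $u$ equal to $\max(u',\ell)$ on $O$ and to $\ell$ elsewhere is continuous and psh.

On $f^i(Y)$, we have $\log\|g\|\leq-L+c_1n$. So this set is contained in $O$, and $\ell\leq-L-1<u'$ on it. Thus $u=u'$ near the support of $(f^i)_*\nu$, which gives $(f^i)_*\nu\leq(\ddc u)^k$. Finally, $\|g\|\leq 2R'$ on $\U$, so $-L\leq u\leq L+C$ there. The claim is proved.
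\endproof

\noindent
{\bf Closing the other orbits.}
For $x\in\C^k$, put $H(x):=Df^n(f^{-n_-}(x))$.

\begin{lemma} \label{lemma_multipliers}
If $c_2$ is large enough and $x\in Y\setminus Z$, then $H(x)$ has $p$ eigenvalues of modulus larger than $2d_+^{tn/2}$ and $k-p$ eigenvalues of modulus smaller than $\frac12d_-^{-tn/2}$.
\end{lemma}
\proof
Write $x_j:=f^j(x)$. Let $(H_j)_{j\in\Z}$ be the $n$-periodic sequence of invertible matrices such that $H_j=Df(x_j)$ for $-n_-\leq j<n_+$. Its product over this period is $H(x)$. We call {\it solution} a non-zero sequence of vectors $(v_j)_{j\in\Z}$ with $v_{j+1}=H_jv_j$. For $j\in W$, we have $v_j=Df^j(x)v_0$.

\medskip\noindent
{\bf Claim.} For every solution and every $i\in\Z$, we have
$$\max_{j\in W}\|v_{i+j}\|>\frac A2\,\|v_i\|.$$

\smallskip

By periodicity, we may assume $0\leq i<n$. By Lemma \ref{lemma_almost}, for $-n\leq l\leq 2n$ we have $\|x_l\|\leq R$ and $\|H_l-Df(x_l)\|\leq e^{Cn-L}$. These matrices and their inverses are bounded by $C$. So for $j\in W$,
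$$\|Df^j(x_i)v_i-v_{i+j}\|\leq e^{Cn-L}\|v_{i+j}\|.$$
For $c_2$ large, this gives $\|Df^j(x_i)v_i\|\leq 2\|v_{i+j}\|$. The claim follows because $x_i$ is not in $B(\{0\},k-1,A)$.

\medskip

Suppose that $H(x)$ has an eigenvalue $\lambda$ with $\frac12d_-^{-tn/2}\leq|\lambda|\leq 2d_+^{tn/2}$. There is a solution with $v_{j+n}=\lambda v_j$ for all $j$. The sequence $|\lambda|^{-j/n}\|v_j\|$ is periodic, so it is maximal at some index $i$. For $j\in W$, we get
$$\|v_{i+j}\|\leq|\lambda|^{j/n}\|v_i\|\leq 2\max\big(d_+^{tn_+/2},d_-^{tn_-/2}\big)\|v_i\|=\frac A2\|v_i\|.$$
This contradicts the claim. So no eigenvalue lies in this annulus.

It remains to count the eigenvalues on each side. Let $E^s$ (resp. $E^u$) be the space of vectors $v_0$ such that $v_j\to0$ as $j\to+\infty$ (resp. $j\to-\infty$). Its dimension is the number of eigenvalues of modulus smaller (resp. larger) than $1$, and $\dim E^s+\dim E^u=k$.

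Take $v_0\neq0$ in $E^s$ and let $i$ be an index where $\|v_j\|$ is maximal among all $j\geq-n_-$. If $i\geq0$, then all indices in $i+W$ are at least $-n_-$, which contradicts the claim since $A/2>1$. So $i\in V_-$ and
$$\max_{j\in W}\|v_j\|=\max_{j\in V_-}\|v_j\|.$$
As $x\notin B(V_-,p-1,1)$, the codimension of $E^s$ is at least $p$. Reversing time and using $x\notin B(V_+,k-p-1,1)$, we see that the codimension of $E^u$ is at least $k-p$. Hence $\dim E^s=k-p$ and $\dim E^u=p$.
\endproof

\begin{proposition} \label{prop_closing}
If $c_2$ is large enough, every $x\in Y\setminus Z$ is a regular point of $g$, and there is a point $x^*\in S_n(t)$ with $\|x-x^*\|\leq d^{-n}$. The map $x\mapsto x^*$ can be chosen injective on each set $g^{-1}(z)\setminus Z$ with $\|z\|=e^{-L}$.
\end{proposition}
\proof
We have $Dg(x)=(H(x)-\id)\,Df^{-n_-}(x)$. Lemma \ref{lemma_multipliers} gives $|\det(H(x)-\id)|\geq 2^{-k}$. Since $\|H(x)\|\leq e^{Cn}$, Cramer's rule shows that $\|Dg(x)^{-1}\|\leq e^{Cn}$.

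On a ball of center $x$ and radius $e^{-Cn}$, the maps $f^j$, $j\in W$, are bounded by $R+1$. By the chain rule, $Dg$ and $H$ are $e^{Cn}$-Lipschitz on this ball. So there is a constant $c_3$, independent of $c_2$, such that the map
$$y\mapsto y-Dg(x)^{-1}g(y)$$
is $\frac12$-Lipschitz on the ball of center $x$ and radius $e^{-c_3n}$. In particular, $g$ is injective on this ball. The above map moves $x$ by at most $e^{Cn-L}$. For $c_2$ large, it has therefore a fixed point $x^*$ with
$$\|x-x^*\|\leq 2e^{Cn-L}\leq\min\Big(d^{-n},\frac13e^{-c_3n}\Big).$$
Then $g(x^*)=0$, that is, $x^*\in P_n$. If two points of the same fiber have the same image $x^*$, their distance is smaller than $e^{-c_3n}$, so they are equal.

The matrix $Df^n(x^*)$ is conjugate to $H(x^*)$, and $\|H(x^*)-H(x)\|\leq e^{Cn-L}$. The eigenvalues of two $k\times k$ matrices $H,H'$ can be paired so that paired eigenvalues differ by at most
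$$C(\|H\|+\|H'\|)^{1-1/k}\|H-H'\|^{1/k},$$
see \cite[Chapter VIII]{Bhatia}. In our case, this is at most $\frac12d_-^{-n/2}$ when $c_2$ is large. By Lemma \ref{lemma_multipliers}, the point $x^*$ belongs to $S_n(t)$.
\endproof

\section{Equidistribution of saddle periodic points} \label{section_equi}

We keep the notation of the last section and write $\sigma:=\sigma_{e^{-L}}$. For $\|z\|=e^{-L}$, let $m(z)$ be the number of points of $g^{-1}(z)\cap Z$, counted with multiplicity. By \eqref{eq_fibers} and Lemma \ref{lemma_Z},
\begin{equation} \label{eq_m}
\int m(z)\,d\sigma(z)=\nu(Z)\leq e^{C\sqrt{n\log n}}\Lambda^{k-1+t}.
\end{equation}

\medskip\noindent
{\bf End of the proof of Theorem \ref{th_count}.}
By Lemma \ref{lemma_g} and Proposition \ref{prop_closing}, the set $g^{-1}(z)\setminus Z$ consists of $d^n-m(z)$ distinct points and injects into $S_n(t)$. Hence
$$0\leq d^n-\#S_n(t)\leq m(z).$$
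Integrate with respect to $\sigma$, use \eqref{eq_m} and divide by $d^n=\Lambda^k$.
\hfill $\square$

\medskip\noindent
{\bf End of the proof of Theorem \ref{th_main}.}
Take $t=0$. We only use that $S_n(0)\subset Q_n\subset P_n$ and that each point of $Q_n$ is counted at most with its multiplicity.

Assume first that $\alpha=2$. For $\|z\|=e^{-L}$, the map $x\mapsto x^*$ pairs $d^n-m(z)$ points of $g^{-1}(z)$ with points of $Q_n$ at distance at most $d^{-n}$. In each of the two sets, at most $m(z)$ points are left unpaired. Therefore,
$$\Big|\sum_{x\in Q_n}\varphi(x)-\sum_{g(x)=z}\varphi(x)\Big|\leq 2m(z)\|\varphi\|_\infty+C\|\varphi\|_{\Cc^1}.$$
Integrating with respect to $\sigma$ and using \eqref{eq_fibers} and \eqref{eq_m}, we get
$$\Big|\sum_{x\in Q_n}\varphi(x)-\langle\nu,\varphi\rangle\Big|\leq e^{C\sqrt{n\log n}}\Lambda^{k-1}\|\varphi\|_{\Cc^1}.$$
Together with Proposition \ref{prop_nu}, this gives the theorem for $\alpha=2$.

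For $0<\alpha<2$, let $\varphi_r$ be the convolution of $\varphi$ with a smooth radial kernel at the scale $r:=\Lambda^{-1/2}$. Then
$$\|\varphi-\varphi_r\|_\infty\leq Cr^\alpha\|\varphi\|_{\Cc^\alpha}\qquad\text{and}\qquad\|\varphi_r\|_{\Cc^2}\leq Cr^{\alpha-2}\|\varphi\|_{\Cc^\alpha}.$$
We apply the previous case to $\varphi_r$. Since $\Lambda^{-1}r^{\alpha-2}=r^\alpha=d^{-\alpha n/2k}$, the theorem follows.
\hfill $\square$

\medskip

The example for Proposition \ref{prop_example} is an iterate of a shift-like map in the sense of Bedford-Pambuccian \cite{BP}. The hyperbolicity of such perturbations of one-variable polynomials was studied by Bera \cite{Bera}. We prove the few facts we need.

\medskip\noindent
{\bf Proof of Proposition \ref{prop_example}.}
For $0<|c|\leq 1/20$, let
$$f_c(\xi_1,\ldots,\xi_k):=(\xi_k,\ \xi_2^2+c\xi_1,\ \ldots,\ \xi_k^2+c\xi_{k-1}).$$
This is an automorphism of degree $2$, and $I_+$ is the point at infinity of the $\xi_1$-axis. Solving successively for $\xi_k,\ldots,\xi_1$, we see that the inverse has degree $2^{k-1}$ and that its part of top degree depends only on the first coordinate. So $I_-$ is the part at infinity of the hyperplane $\{\xi_1=0\}$. Hence $f_c$ is of H\'enon type, with $p=k-1$ and $d=2^{k-1}$. The fixed points of $f_c^n$ are the vectors $(\xi_1,\ldots,\xi_k)$ obtained from the $(k-1)n$-periodic solutions of
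\begin{equation} \label{eq_recursion}
\xi_{j+k-1}=\xi_j^2+c\,\xi_{j-1},\qquad j\in\Z.
\end{equation}

For $c=0$, there are $d^n$ such solutions $\xi^0$, obtained by choosing $\xi^0_2,\ldots,\xi^0_k$ among the roots of $\zeta^{2^n}=\zeta$. On each residue class modulo $k-1$, the modulus of $\xi^0_j$ is constant, equal to $0$ or $1$. Two distinct solutions are at distance at least $1$ in $\ell^\infty(\Z)$, because repeated squaring moves any point $\zeta\neq1$ of the unit circle to distance at least $1$ from the point $1$.

Consider the operator $\Lc v:=(v_{j+k-1}-2\xi_j^0v_j)_j$ on $\ell^\infty(\Z)$. On each residue class, it is either a shift, or a shift minus twice an isometric multiplication. So it is invertible and $\|\Lc^{-1}\|\leq 1$. The sequence $\xi^0+v$ solves \eqref{eq_recursion} if and only if
$$v=\Lc^{-1}\big(v_j^2+c\,\xi^0_{j-1}+c\,v_{j-1}\big)_j.$$
The right hand side is a contraction of the ball $\|v\|_\infty\leq 1/10$. Its unique fixed point is $(k-1)n$-periodic and depends continuously on $c$. We obtain $d^n$ distinct fixed points of $f_c^n$, hence all of them by Lemma \ref{lemma_g}.

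Exactly $2^{-n}d^n$ of these points come from solutions with $\xi_k^0=0$. They satisfy $|\xi_k|\leq 1/10$, and the others satisfy $|\xi_k|\geq 9/10$. Choose a smooth function $\varphi$ with compact support which equals $1$ when $|\xi_k|\leq 1/10$ and $\max_j|\xi_j|\leq 2$, and vanishes when $|\xi_k|\geq 9/10$. Then
$$d^{-n}\sum_{x\in P_n}\varphi(x)=2^{-n}=d^{-\frac n{k-1}}.$$
Letting $n\to\infty$ in Theorem \ref{th_main} gives $\langle\mu,\varphi\rangle=0$. This proves the first assertion.

The linearization of \eqref{eq_recursion} at $\xi^0+v$ differs from $\Lc$ by an operator of norm at most $1/4$. So it has no non-zero bounded solution, and $Df_c^n$ has no eigenvalue of modulus $1$ at the corresponding point. This holds for all $|c|\leq 1/20$, including $c=0$. Hence the number of eigenvalues of modulus larger than $1$ does not depend on $c$. For $c=0$, it is the number of indices $2\leq j\leq k$ with $\xi_j^0\neq0$. So the points with $\xi_k^0=0$ have fewer than $p$ expanding eigenvalues and are not in $S_n(0)$. This proves the second assertion.
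\hfill $\square$

\begin{remark} \rm
At most $2d^{n/2}$ points of $P_n$ have minimal period smaller than $n$, and $d^{n/2}\leq\Lambda^{k-1}$. So Theorems \ref{th_main} and \ref{th_count} remain true if one keeps only the points of exact period $n$.
\end{remark}

\begin{remark} \rm
The factor $e^{c\sqrt{n\log n}}$ comes only from Proposition \ref{prop_slow}, where we balance the losses $n^{CN}$ and $e^{Cn/N}$. We do not know whether it can be replaced by a power of $n$.
\end{remark}

\end{document}
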